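\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\newcommand{\dC}{\mathbb C}
\newcommand{\dR}{\mathbb R}
\newcommand{\dN}{\mathbb N}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\dT}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\e}{\mathrm{e}}

\begin{document}

\title[Piatetski-Shapiro via nilsequences]{Piatetski-Shapiro sequences via nilsequences: torus covers and arbitrary rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $c>1$ be any non-integer. We prove that
\[\sum_{n\le N}\varphi(n^c)=\int_0^N\varphi(x^c)\,dx+o(N)\]
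for every bounded function $\varphi$ that has bounded rank with respect to a balanced hierarchy of tilings. No self-similarity, Diophantine condition or pseudorandomness is assumed. The formula applies to every orbit, in every direction, on every branched cover of a flat torus, and to every extension of an irrational rotation by a step function with values in a compact group. In particular, every infinite straight-line orbit of irrational slope on a square-tiled surface is equidistributed at the times $n^c$. It also follows that the sum of digits of $\floor{n^c}$ is equidistributed in residue classes in every Ostrowski numeration system.
\end{abstract}

\maketitle

\section{Introduction}
The sequences $\floor{n^c}$ with a non-integer exponent $c>1$ have served as a test case for sparse sets of integers ever since Piatetski-Shapiro~\cite{P53} counted their prime values for $c$ near $1$. The basic question about a bounded arithmetic function $\varphi$ is whether it obeys the substitution rule
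\begin{equation}\label{rule}
\sum_{n\le N}\varphi(\floor{n^c})=\frac1c\sum_{1\le m\le N^c}\varphi(m)m^{\frac1c-1}+o(N).
\end{equation}
For functions defined by digits, the model result is the following~\cite{MR05}.

\begin{thmA}[Mauduit and Rivat]
If $1<c<7/5$, then every $q$-multiplicative function of modulus $1$ satisfies~\eqref{rule}, with a power saving in the error term.
\end{thmA}

Deshouillers, Drmota and Morgenbesser~\cite{DDM12} treated automatic sequences in the same range. Spiegelhofer~\cite{S14} asked for which $\varphi$ the rule~\eqref{rule} holds, and reduced this to a question on Beatty sequences. He reached $c\le1.42$ for the Thue--Morse sequence and $c<4/3$ for the Zeckendorf sum of digits. The same reduction later gave $c<3/2$ \cite{MS17} and $c<2$ \cite{S20} for the Thue--Morse sequence. The level of distribution needed in~\cite{S20} has a Zeckendorf analogue~\cite{DMS}.

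Linear approximation stops at $c=2$. Beyond it there are results for digit sums in bases that are large in terms of $c$~\cite{M11}, for synchronizing automatic sequences~\cite{DDMSS}, and for nilsequences~\cite{F09}. For the Thue--Morse sequence, the integer exponents $2$ and $3$ are treated in~\cite{MR09} and~\cite{S23}.

The same question arises in dynamics. Given a flow of zero entropy, is \emph{every} equidistributed orbit still equidistributed at the times $n^c$? For horocycle flows this is a conjecture of Shah, which Venkatesh~\cite{V10} proved on compact quotients for $c$ close to $1$. His argument also rests on linear approximation. It extends to flows with power-saving bounds for twisted ergodic integrals, again for $c$ close to $1$; see~\cite{A24}, and~\cite{Fo22} for such bounds on translation surfaces.

In this article we prove the substitution rule for all non-integer $c>1$ and for a class of functions defined by a purely combinatorial condition (Theorem~\ref{main}). We give three applications.

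The first is the rule~\eqref{rule} for every function computed from the base-$q$ digits, read in order, with bounded memory. The computation may change from one digit position to the next.

The second and principal application answers the dynamical question for straight-line flows on all branched covers of flat tori, and for compact group extensions of rotations by step functions. It covers all exponents, all orbits and all directions. Liouville directions are included, as are directions in which the flow is not uniquely ergodic.

The third concerns the sum of digits in the Ostrowski system of an arbitrary irrational number. The golden ratio gives the Zeckendorf system considered in~\cite{S14}.

For the proof we write $\varphi$ as a bounded sum of products in which each factor sees only one window of scales. Removing digits by the Cauchy--Schwarz inequality until a Gowers norm remains is the idea of~\cite{S20}, where the argument of $\varphi$ is linear. Here the argument is locally a polynomial. We give each window a direction of its own along which the degree drops, subdivide the window, and repeat (Lemma~\ref{boxes}). The remaining Gowers norm need not be small. We therefore use the inverse theorem of Green, Tao and Ziegler~\cite{GTZ} to replace the windows by nilsequences, one at a time from the bottom up. Nilsequences are then handled with the equidistribution theory of Green and Tao~\cite{GT12}, as in~\cite{F09}. The method gives no explicit error term, and we do not treat integer exponents.

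We write $\e(x)=\exp(2\pi ix)$ and $\dT=\dR/\dZ$. For a vector $z$, $|z|$ is the maximum norm and $\|z\|$ is the distance to the nearest integer point. The symbol $\E$ denotes an average, and $\E_n$ is the average over $N<n\le2N$. Complex conjugation is denoted by $\mathcal C$, and $|\omega|$ is the number of ones in $\omega\in\{0,1\}^s$.

\section{Main results}
Let $C\ge1$ be an integer. A \emph{$C$-hierarchy} consists of a partition of $[0,\infty)$ into intervals $[b,b')$ for each level $j\ge0$. These intervals are the \emph{$j$-tiles}. Each carries a label from $\{1,\dots,C\}$, and we require the following.
\begin{itemize}
\item[(H1)] The label of a $0$-tile determines its length. Each $(j+1)$-tile is a union of $j$-tiles, and its label determines the sequence of their labels.
\item[(H2)] Each $j$-tile has length between $2^j/C$ and $C2^j$.
\item[(H3)] Let $x_j(t)\in\dZ^C$ count, label by label, the $j$-tiles contained in $[0,t)$. There is $\theta_j\in\dR^C$ such that $|t\theta_j-x_j(t)|\le C$ for all $t\ge0$.
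\end{itemize}
The last condition says that the tilings are balanced. The subdivision rule may vary with $j$.

The \emph{pattern} of $\varphi:[0,\infty)\to\dC$ on a tile $[b,b')$ is the function $u\mapsto\varphi(b+u)$ on $[0,b'-b)$. We call $\varphi$ \emph{admissible} if $|\varphi|\le1$, if $\varphi$ is constant on $0$-tiles, and if for each $j$ the patterns on the $j$-tiles with any given label span a space of dimension at most $C$.

\begin{thm}\label{main}
Let $c>1$ be a non-integer and let $C\ge1$. Uniformly for all $C$-hierarchies and all admissible $\varphi$,
\[
\sum_{n\le N}\varphi(n^c)=\int_0^N\varphi(x^c)\,dx+o(N).
\]
In particular, \eqref{rule} holds if $t\mapsto\varphi(\floor t)$ is admissible.
\end{thm}

The theorem follows from two propositions, for which we need some terminology. A \emph{nilmanifold} is a quotient $G/\Gamma$ of a connected, simply connected nilpotent Lie group by a lattice. A set $\cN$ of functions on $\dR$ is a \emph{nilfamily} if there are a nilmanifold and a constant $B$ such that every member has the form
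\[
t\mapsto\Phi(\exp(tv)y),\qquad \|\Phi\|_{\mathrm{Lip}}\le B,\quad |v|\le B,\quad y\in G/\Gamma .
\]
Here $v$ lies in the Lie algebra, and the Lipschitz norm includes the supremum norm. By passing to product manifolds, we see that nilfamilies are preserved under finite unions and under sums and products of boundedly many members. They are also preserved under arbitrary translations and bounded dilations of $t$.

A Lipschitz function $\chi:\dR^C\to[0,1]$ is \emph{narrow} if it is supported in a cube of side less than $1$. The Gowers norm of a bounded, compactly supported $F:\dR\to\dC$ is given by
\[
\|F\|_{U^s}^{2^s}=\int_{\dR^{s+1}}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}F(v+\omega\cdot h)\,dv\,dh .
\]
The first proposition says that a single Gowers uniform window forces cancellation, whatever happens at the larger scales.

\begin{prp}\label{uniform}
There is $\eta=\eta(c,C)>0$ such that for every nilfamily $\cN$ there is $s\ge2$ with the following property. Fix a narrow function $\chi$. Let $1\le T=2^j\le N^{c-1/3}$, $0\le\xi\le1$ and $\Psi\in\cN$. Let $V$ be admissible and constant on $j$-tiles. Let $F$ be bounded by $1$, supported in $[0,C]$ and of total variation at most $N^\eta$. Put
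\begin{equation}\label{defw}
w(t)=\sum_bV(b)\,\chi\bigl(t\theta_j-x_j(b)\bigr)\,F\Bigl(\frac{t-b}T\Bigr),
\end{equation}
where $b$ runs over the left endpoints of the $j$-tiles. Then
\[
\E_n\,w\bigl((n+\xi)^c\bigr)\Psi\bigl((n+\xi)^c\bigr)\to0
\]
as $N\to\infty$ and $\|F\|_{U^s}\to0$, uniformly in the hierarchy and in $j,\xi,\Psi,V,F$.
\end{prp}

The second proposition treats nilfamilies on almost all short intervals.

\begin{prp}\label{nil}
Let $\cN$ be a nilfamily and let $L=\floor{N^{1/4}}$. Uniformly for $\Psi\in\cN$ and $0\le\xi\le1$,
\[
\E_n\Bigl|\E_{1\le h\le L}\Bigl(\Psi\bigl((n+h+\xi)^c\bigr)-\Psi\bigl((n+h)^c\bigr)\Bigr)\Bigr|^2\to0 .
\]
\end{prp}

\section{Applications}
At the cost of enlarging $C$, we may dilate a hierarchy by a fixed factor, or add boundedly many finer levels at the bottom. If $X^{-1}\int_0^X\varphi$ converges, then integration by parts shows that $N^{-1}\int_0^N\varphi(x^c)\,dx$ has the same limit.

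\subsection{Digital sequences}
\begin{cor}\label{digital}
Let $q\ge2$ and let $\varphi:\dN\to\dC$ be bounded. Suppose that the matrices $\bigl(\varphi(aq^k+b)\bigr)_{a\ge0,\,0\le b<q^k}$ have rank bounded independently of $k$. Then~\eqref{rule} holds for every non-integer $c>1$.
\end{cor}
\begin{proof}
Use one label and the $j$-tiles $[aq^k,(a+1)q^k)$, where $k=\floor{j/\log_2q}$.
\end{proof}
The rank is at most $1$ for a $q$-multiplicative function, and it is bounded for an automatic sequence. More generally, it is at most $R$ if $\varphi$ is computed by reading the digits in order with $R$ states of memory.

\subsection{Rotations and covers of tori}\label{rot}
Let $\alpha=[0;a_1,a_2,\dots]$ be irrational, with convergents $p_k/q_k$, where $q_{-1}=0$ and $q_0=1$. For each $k\ge0$ the half-line is divided into long blocks $L_k$ of length $q_k$ and short blocks $S_k$ of length $q_{k-1}$. The first block is long, and
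\[
L_{k+1}=L_k^{a_{k+1}}S_k,\qquad S_{k+1}=L_k .
\]
The sequence of blocks of order $k$ is a characteristic Sturmian word, so it is balanced~\cite[Chapter~2]{L02}. Attach each short block to the long block before it. In order $k+1$ this gives two kinds of \emph{superblocks}, namely $L_k^aS_k$ and $L_k^aS_kL_k$, where $a=a_{k+1}$.

Large partial quotients leave gaps between the scales $q_k$, which we fill as follows. Given $j$, choose $k$ with $q_k\le2^j<q_{k+1}$. Let $m$ be the largest power of $2$ with $mq_k\le2^j$, so that $m\le a$. From the beginning of each superblock of order $k+1$, cut off $\floor{a/m}-1$ pieces $L_k^m$. These are the $j$-tiles with label $1$. The rest of the superblock is a $j$-tile with label $2$ or $3$, according to its kind.

\begin{lem}\label{ostrowski}
These tiles form a $C$-hierarchy with an absolute constant $C$. Moreover, let $x\in\dT$ and divide $\dT$ into $D$ arcs, single points being allowed. The \emph{itinerary} of a tile $[b,b')$ is the sequence of arcs containing $x+u\alpha$ for the integers $b\le u<b'$. For each $j$, the $j$-tiles have $O_D(1)$ different itineraries.
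\end{lem}
\begin{proof}
The lengths lie between $mq_k$ and $3mq_k$, which gives (H2). When $j$ increases by $1$, either $m$ doubles, or $k$ increases and the new tiles are unions of the old superblocks. In both cases (H1) holds.

By balance, the number of superblocks of the second kind among the first $n$ is $\beta n+O(1)$ for some $\beta$. The two kinds have comparable lengths, so (H3) follows for the labels $2$ and $3$. It then follows for the label $1$, because the lengths of the $j$-tiles in $[0,t)$ add up to $t+O(2^j)$.

Put $\delta=q_k\alpha-p_k$, so that $|\delta|\asymp1/q_{k+1}$. The left endpoint of a $j$-tile has the form $b=imq_k+\sum_{l>k}\varepsilon_lq_l$, with $0\le im\le a$ and $0\le\varepsilon_l\le a_{l+1}$. Since $\sum_{l>k}a_{l+1}/q_{l+1}\ll1/q_{k+1}$, we have
\[
b\alpha\equiv im\delta+O(|\delta|)\pmod 1 .
\]
Thus the points $b\alpha$ lie in clusters of diameter $O(|\delta|)$ and spacing $m|\delta|$, all within $O(1/q_k)$ of $0$.

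The itinerary is determined by the label and by the position of $b\alpha$ relative to the points $z-x-u\alpha$, where $0\le u<3mq_k$ and $z$ is an endpoint of an arc. Fix $z$. These points form $q_k$ progressions of step $-\delta$. Each progression spans an interval of length at most $3m|\delta|\le3/q_k$, and their first terms are $\gg1/q_k$ apart. Hence only $O(1)$ of these intervals meet a cluster. Each such interval meets $O(1)$ clusters, and each cluster contains $O(1)$ terms of the progression. So the points $b\alpha$ take $O(1)$ positions for each $z$.
\end{proof}

\begin{thm}[Extensions of rotations]\label{skew}
Let $K$ be a compact group, let $h:\dT\to K$ be a step function, and let $\alpha$ be irrational. Put $R(x,g)=(x+\alpha,h(x)g)$. For every non-integer $c>1$ and every continuous $\Phi$ on $\dT\times K$, the function $\varphi(m)=\Phi(R^mz)$ satisfies~\eqref{rule}, uniformly in $z$ and $\alpha$.
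\end{thm}
\begin{proof}
By the Peter--Weyl theorem and uniform approximation, we may take $\Phi(x,g)=1_I(x)\pi_{ab}(g)$. Here $I$ is an arc and $\pi_{ab}$ is an entry of a finite-dimensional unitary representation $\pi$. Writing $R^mz=(x_m,g_m)$, we have
\[
\pi(g_{b+u})=\pi\bigl(h(x_{b+u-1})\cdots h(x_b)\bigr)\pi(g_b).
\]
Divide $\dT$ into arcs on which $h$ and $1_I$ are constant. The patterns on tiles with a given itinerary then span a space of dimension at most $\dim\pi$. Add a bottom level of unit intervals, and apply Lemma~\ref{ostrowski} and Theorem~\ref{main}.
\end{proof}

\begin{thm}[Covers of tori]\label{covers}
Let the translation surface $M$ be a finite branched cover of a flat torus. Let $\phi_t$ be the straight-line flow on $M$ with any nonzero velocity, and let $z$ be a point whose forward orbit avoids the singularities. For every non-integer $c>1$ and every continuous $\Phi$ on $M$,
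\[
\frac1N\sum_{n\le N}\Phi(\phi_{n^c}z)-\frac1N\int_0^N\Phi(\phi_{x^c}z)\,dx\to0 .
\]
Hence $(\phi_{n^c}z)_{n\ge1}$ is equidistributed whenever the orbit of $z$ is. If $M$ is a connected square-tiled surface, this is so for every irrational slope.
\end{thm}
\begin{proof}
If the direction is rational on the torus, the orbit is periodic. The claim then follows from the equidistribution of $\lambda n^c$ modulo $1$ for $\lambda\ne0$.

Otherwise we may assume that the torus is $\dT^2$, that the velocity is $\lambda(\alpha,1)$ with $\lambda>0$ and $\alpha\in(0,1)$ irrational, and that $z$ lies over $(x,0)$. At time $m/\lambda$ the orbit lies over $(x+m\alpha,0)$. Divide the circle $\dT\times\{0\}$ into single points and open arcs of length less than $\varepsilon$. Include among the single points all those whose orbit on the torus meets a branch point at some time in $[0,1/\lambda]$. Number the sheets over each arc.

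The strip swept out by an open arc in time $1/\lambda$ contains no branch point. Hence the sheet at step $m+1$ is determined by the sheet at step $m$ and the arcs at steps $m$ and $m+1$. So the sequence of arcs and sheets along a tile is determined by its itinerary and its first sheet.

Up to an error tending to $0$ with $\varepsilon$, the value $\Phi(\phi_tz)$ is a function of the arc and the sheet at step $\floor{\lambda t}$ and of the first $\lceil\log_2(1/\varepsilon)\rceil$ binary digits of the fractional part of $\lambda t$. Dilate the hierarchy by $1/\lambda$ and add levels at the bottom. By Lemma~\ref{ostrowski} this approximating function has boundedly many patterns on each level, so Theorem~\ref{main} applies. The last assertion follows from Veech's dichotomy~\cite{V89}.
\end{proof}

\subsection{The Ostrowski sum-of-digits function}
Let $s_\alpha(m)=\sum_k\varepsilon_k$, where $m=\sum_k\varepsilon_kq_k$ is the greedy expansion.

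\begin{thm}\label{sumofdigits}
For every irrational $\alpha\in(0,1)$, every non-integer $c>1$ and all integers $r\ge1$ and $a$,
\[
\bigl|\{n\le N:s_\alpha(\floor{n^c})\equiv a\bmod r\}\bigr|=\frac Nr+o(N).
\]
\end{thm}
\begin{proof}
Let $z\ne1$ be an $r$-th root of unity and put $\varphi(m)=z^{s_\alpha(m)}$. The digit $\varepsilon_k$ of $m$ is the index of its block of order $k$ within its block of order $k+1$. So on a $j$-tile starting at $b$, the difference $s_\alpha(b+u)-s_\alpha(b)$ depends only on $j$, $u$ and the label. Theorem~\ref{main} therefore gives~\eqref{rule}. It remains to show that $\varphi$ has mean $0$.

Put $G_k=\sum_{m<q_k}\varphi(m)$, $g_k=|G_k|/q_k$, $M_k=\max(g_k,g_{k-1})$ and $\delta=2-|1+z|$. For $k\ge1$,
\[
G_{k+1}=(1+z+\dots+z^{a_{k+1}-1})G_k+z^{a_{k+1}}G_{k-1}.
\]
This gives $g_{k+1}\le(g_k+M_k)/2$ in all cases, and $g_{k+1}\le(1-\delta/4)M_k$ if $a_{k+1}\ge2$. If $a_{k+1}=a_{k+2}=1$, then $G_{k+2}=(1+z)G_k+zG_{k-1}$, so $g_{k+2}\le(1-\delta/3)M_k$. Thus $M_{k+3}\le(1-\delta/8)M_k$, and $M_k\to0$. The average of $\varphi$ over any block of order $k$ has modulus at most $M_k$, so $\varphi$ has mean $0$.
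\end{proof}

\section{Proofs of the main results}
Implied constants may depend on $c$ and $C$. Let $\ell_j\in\dR^C$ list the lengths of the $j$-tiles, with entry $0$ for an unused label.

\begin{lem}\label{basic}
\textup{(a)} For $i\le j$ there is an integer matrix $A$, with entries $O(2^{j-i})$, such that $\theta_i=A\theta_j$ and $x_i(b)=Ax_j(b)$ for all left endpoints $b$ of $j$-tiles. Moreover $\ell_j\cdot x_j(b)=b$, $\ell_j\cdot\theta_j=1$ and $|\theta_j|\ll2^{-j}$.

\textup{(b)} Let $\varphi$ be admissible. For each $j$ there are at most $C^2$ \emph{basic} $j$-tiles $\rho$, with left endpoints $b_\rho$, and functions $V_{j,\rho}$ constant on $j$-tiles, such that
\[
\varphi(b+u)=\sum_\rho V_{j,\rho}(b)\varphi(b_\rho+u)
\]
on every $j$-tile $[b,b')$. The coefficient $V_{j,\rho}(b)$ vanishes unless the tile has the label of $\rho$, and then it depends linearly on the pattern. Each $V_{j,\rho}/2$ is admissible.
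\end{lem}
\begin{proof}
For (a), let $A$ count the $i$-tiles in each kind of $j$-tile. The identities for $x_j(b)$ are clear. Divide them by $b$ and let $b\to\infty$. The bound for $\theta_j$ follows from (H2).

For (b), choose among the patterns of each label a basis whose determinant has modulus at least half the supremum. By Cramer's rule all coefficients are at most $2$ in modulus. On tiles of a given higher level and label, the pattern of $V_{j,\rho}$ is a linear function of the pattern of $\varphi$. This gives admissibility.
\end{proof}

We use filtrations $G=G_0=G_1\supseteq G_2\supseteq\cdots$ by rational connected subgroups, as in~\cite{GT12}. A map $g:\dR^r\to G$ is \emph{polynomial} if $\log g$ is a polynomial whose coefficients of degree $i$ lie in the Lie algebra of $G_i$. These maps form a group. A \emph{horizontal character} is a continuous homomorphism $\Lambda:G\to\dR$ with $\Lambda(\Gamma)\subseteq\dZ$. We need two deep results.

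\begin{thmB}[{\cite[Theorem~1.2]{GT10}, based on~\cite{GTZ}}]
Given $s\ge2$ and $\delta>0$, there are a constant $B$ and finitely many filtered nilmanifolds with the following property. For every $f:\{1,\dots,M\}\to[0,1]$ there is a sequence $\psi(x)=\Phi(g(x)\Gamma)$ on one of them, with $g$ polynomial and $\|\Phi\|_{\mathrm{Lip}}\le B$, such that $0\le\psi\le1$ on $\{1,\dots,M\}$ and $\|f-\psi\|_{U^s[M]}\le\delta$.
\end{thmB}
Here $U^s[M]$ is the normalized Gowers norm on the interval. The dependence on $x\bmod q$ and $x/M$ allowed in~\cite{GT10} has been absorbed into two additional circle factors.

\begin{thmC}[{\cite[Theorem~8.6]{GT12}, as corrected in the erratum}]
Fix a filtered nilmanifold and $\delta>0$. There are a constant $B$ and a finite set of nontrivial horizontal characters with the following property. Let $N_1,N_2\ge B$ and let $g:\dZ^2\to G$ be polynomial. Suppose that
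\[
\Bigl|\E_{n_1\le N_1,\,n_2\le N_2}\Phi(g(n_1,n_2)\Gamma)-\int\Phi\Bigr|>\delta\|\Phi\|_{\mathrm{Lip}}
\]
for some $\Phi$. Then, for one of these characters $\Lambda$, we have $\Lambda\circ g=\sum\alpha_{ab}\binom{n_1}a\binom{n_2}b$ with $\|\alpha_{ab}\|\le BN_1^{-a}N_2^{-b}$.
\end{thmC}

For a narrow function $\kappa$, let $\kappa^*$ be a narrow function equal to $1$ on the support of $\kappa$. Part (a) of the next lemma is a variant of the lifting in~\cite[Appendix~C]{GTZ}.

\begin{lem}\label{lift}
\textup{(a)} Fix a filtered nilmanifold, a constant $B$ and a compactly supported Lipschitz function $\kappa$ on $\dR^r$. The functions
\[
t\mapsto\sum_{x\in\dZ^r}\kappa(t\theta-x)\,\Phi\bigl(\exp(tv)g(x)\Gamma\bigr),
\]
with $|\theta|,|v|,\|\Phi\|_{\mathrm{Lip}}\le B$ and $g$ any polynomial map, form a nilfamily.

\textup{(b)} For every nilfamily $\cN$ and every $D$ there is $A_0$ with the following property. The sequences $(\Psi(P(y)))_{1\le y\le Y}$, with $\Psi\in\cN$ and $P$ a real polynomial of degree at most $D$, have an $\varepsilon$-net of size $O_\varepsilon(Y^{A_0})$ in the supremum norm.

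\textup{(c)} There are finitely many narrow functions $\chi_e$, depending only on $C$, with the following property. For every nilfamily $\cN$ there is a nilfamily $\cN^*$ such that, given a $C$-hierarchy, a level $j$ and $\psi\in\cN$, there are $\Psi_e\in\cN^*$ with
\[
\psi(t-b)=\sum_e\chi_e\bigl(t\theta_j-x_j(b)\bigr)\Psi_e(t)
\]
whenever $t$ lies in a $j$-tile starting at $b$.
\end{lem}
\begin{proof}
(a) Let $\widetilde G$ consist of the pairs $(g,z)$, with $g:\dR^r\to G$ polynomial and $z\in\dR^r$, under the product
\[
(g,z)(g',z')=\bigl(g\,g'(\cdot+z),\,z+z'\bigr).
\]
Translations act unipotently on polynomials, so $\widetilde G$ is a connected, simply connected nilpotent group. The pairs with $g(\dZ^r)\subseteq\Gamma$ and $z\in\dZ^r$ form a lattice. The function
\[
\widetilde\Phi(g,z)=\sum_{x\in\dZ^r}\kappa(z-x)\Phi(g(x-z)\Gamma)
\]
is right invariant under this lattice, and it has bounded Lipschitz norm on the quotient. The function in the statement is the value of $\widetilde\Phi$ at $(\exp(tv),t\theta)(g,0)$. The first factor is a one-parameter subgroup with bounded generator.

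(b) The map $y\mapsto\exp(P(y)v)g_0$ is polynomial for the filtration $(G_{\lceil i/D\rceil})_i$, where $(G_i)$ is the lower central series. Apply (a) with $r=1$, $\theta=1$, generator $0$ and $\kappa(z)=\max(0,1-|z|)$. It shows that our sequences are restrictions of members of a single nilfamily. In a nilfamily the functions $\Phi$ form a precompact set. By nilpotency, $\exp(tv)y$ is $O(Y^{O(1)})$-Lipschitz in $(v,y)$ for $|t|\le Y$. This gives the net.

(c) Choose narrow functions $\kappa_e$ whose sum is $1$ on $[-C,C]^C$. Put $\chi_e=\kappa_e^*$ and
\[
\Psi_e(t)=\sum_{x\in\dZ^C}\kappa_e(t\theta_j-x)\psi(t-\ell_j\cdot x).
\]
These functions lie in a nilfamily by (a), with $g(x)=\exp(-(\ell_j\cdot x)v)g_0$. If $\chi_e(t\theta_j-x_j(b))\ne0$, then only $x=x_j(b)$ can contribute to $\Psi_e(t)$. So the term with index $e$ equals $\kappa_e(t\theta_j-x_j(b))\psi(t-b)$, and we conclude by (H3).
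\end{proof}

\begin{lem}\label{regular}
Given $s\ge2$ and $\delta>0$, there is a nilfamily with the following property. Let $1/C\le\lambda\le C$ and $Q\ge1$. Let $F$ be supported in $[0,\lambda)$, bounded by $1$ and of variation at most $Q$. Then, for some $\psi$ in the family, the function
\[
F'(v)=F(v)-1_{[0,\lambda)}(v)\psi(Qv)
\]
is bounded by $3$, has variation $O_{s,\delta}(Q)$ and satisfies $\|F'\|_{U^s}\le\delta$.
\end{lem}
\begin{proof}
Let $\delta_1$ be small. Sample $F$ at the multiples of $\lambda/M$ in $[0,\lambda]$, where $M=\lceil Q/\delta_1\rceil$. Apply Theorem~B with parameter $\delta_1$ to the real and imaginary parts of the samples, rescaled to $[0,1]$. Interpolate the resulting sequence linearly. By Lemma~\ref{lift}(a), the interpolant has the form $\psi(Qv)$ with $\psi$ in a nilfamily.

The function $F$ differs from the interpolant of its samples by $O(\delta_1)$ in $L^1[0,\lambda]$, and hence by $O(\delta_1^{2^{-s}})$ in $U^s$. The linear interpolant of a finite sequence is an average of translates of the corresponding step function. The Gowers integral of that step function is an average of discrete Gowers inner products of translates of the sequence. By the Gowers--Cauchy--Schwarz inequality, interpolation therefore increases the $U^s$ norm by at most a constant factor. The two end pieces have $L^1$ norm $O(1/M)$. The lemma follows if $\delta_1$ is small enough.
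\end{proof}

\subsection{Proof of Proposition~\ref{uniform}}
We first separate the scales in~\eqref{defw}. Define a function on $\dT^C$ by
\[
f_0(z)=\sum_{x\in\dZ^C}\chi(z-x)F\bigl(\ell_j\cdot(z-x)/T\bigr).
\]

\begin{lem}\label{product}
Let $j=j_0<j_1\le\dots\le j_k$, with $2^{j_k}\ge N^{c+1}$ and $N$ large. For $0\le t\le(3N)^c$, the function $w$ is a linear combination of $O_{k,\chi}(1)$ products
\[
f_0(t\theta_j)\prod_{l=1}^kf_l(t\theta_{j_l}),
\]
with coefficients $O_k(1)$. Each $f_l$ with $l\ge1$ is a function on $\dT^C$ bounded by $1$, with Lipschitz constant $O_\chi(2^{j_l-j_{l-1}})$.
\end{lem}
\begin{proof}
A nonzero term of~\eqref{defw} has $|t-b|=|\ell_j\cdot(t\theta_j-x_j(b))|\ll2^j$. Hence $b$ lies in the first $j_k$-tile, and $|t\theta_{j_l}-x_{j_l}(b)|\ll1$ for all $l$.

Let $A_l$ be the matrix of Lemma~\ref{basic} for the levels $j_{l-1}$ and $j_l$. Choose basic tiles for $V$ on the levels $j_1,\dots,j_k$. On level $j_0$ use the constant pattern $1$ for each label.

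For a basic tile $\rho$ of level $j_l$ and $x\in\dZ^C$, consider the $j_{l-1}$-tile in $\rho$ whose predecessors within $\rho$ are counted by $x$. Let $\nu_l(\rho',\rho;x)$ be the coefficient of the basic pattern $\rho'$ in the pattern of $V$ on that tile. If there is no such tile, put $\nu_l=0$. Expanding from the top down, we obtain
\[
V(b)=\sum_{\rho_0,\dots,\rho_k}a(\rho_k)\prod_{l=1}^k\nu_l(\rho_{l-1},\rho_l;x_{l-1}-A_lx_l),\qquad x_l=x_{j_l}(b),
\]
with $|a|,|\nu_l|\le2$. Conversely, suppose that the product is nonzero for some integer vectors $x_0,\dots,x_k$ with $x_k=0$. Downward induction shows that $x_l=x_{j_l}(b)$ for a unique left endpoint $b$ of a $j$-tile. So for fixed $\rho_0,\dots,\rho_k$, the sum over $b$ in~\eqref{defw} may be replaced by a sum over all such vectors.

For $0<l<k$, insert a finite partition of unity by narrow functions $\kappa_l(t\theta_{j_l}-x_l)$. Since $t\theta_{j_k}=o(1)$, the condition $x_k=0$ is expressed by one further narrow factor $\kappa_k(t\theta_{j_k}-x_k)$, with $\kappa_k=1$ near $0$. Put $\kappa_0=\chi$ and
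\[
f_l(z)=\frac12\sum_{x,x'\in\dZ^C}\kappa_l(z-x)\,\kappa_{l-1}^*(A_lz-x')\,\nu_l(\rho_{l-1},\rho_l;x'-A_lx).
\]
This function is periodic, and at most one term is nonzero, so it satisfies the stated bounds. In the product of the $f_l$, narrowness forces the vector $x'$ in factor $l+1$ to equal the vector $x$ in factor $l$. Thus the product reproduces the sum over $x_0,\dots,x_k$, up to the factor $2^{-k}$.
\end{proof}

A \emph{window} is an interval of levels $W=[i,i']$, where $i=i'$ is allowed. For $t\in\dR$ put
\[
\|t\|_W=2^{i'-i}\|t\theta_{i'}\|,
\]
and for a vector $t$ take the maximum over its entries. This quantity is subadditive. By Lemma~\ref{basic},
\begin{equation}\label{window}
\|t\|_W\ll2^{-i}|t|,\qquad \|t\|_{W'}\ll\|t\|_W\quad\text{for }W'\subseteq W .
\end{equation}
The factor belonging to $W$ in Lemma~\ref{product} changes by $O(\|t-t'\|_W)$ when $t$ is replaced by $t'$.

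We now fix the parameters. With a small constant $\eta_0=\eta_0(c,C)>0$, put
\[
d=\floor c+2,\qquad H=\floor{N^{\eta_0}},\qquad q=\bigl\lfloor(TH^{-1/4}N^{d-c})^{1/d}\bigr\rfloor .
\]
Then $1\le q\le N^{1-1/(3d)}$. Let $j^*$ and $j_\infty$ be the least levels with $2^{j^*}\ge TH^d$ and $2^{j_\infty}\ge N^{c+1}$. Write $f(x)=(x+\xi)^c$, and let $P_n(y)=\sum_{l\le d}a_l(n)y^l$ be the Taylor polynomial of $f(n+qy)$. For $N<n\le2N$ and $|y|\le3H$ we have
\begin{equation}\label{taylor}
|a_l(n)|\asymp TH^{-1/4}(N/q)^{d-l},\qquad |f(n+qy)-P_n(y)|\le T/H .
\end{equation}
With this choice of $q$, the term of degree $d$ is visible on level $j$ and negligible above level $j^*$.

Let $\cP$ be the torus of polynomials of degree at most $d$ with coefficients in $\dT^C$. Choose $n$ uniformly at random, and put
\[
J=P_n\theta_{j^*}+E\in\cP .
\]
Here the coordinates of $E$ are independent of $n$ and of each other, and each has the Fej\'er kernel of order $H^{6d}$ as its density. With probability $1-o(1)$ they are all within $H^{-3d}$ of $0$.

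\begin{lem}\label{jets}
If $\eta_0$ is small enough, then adding the polynomial $(\tau+\tau'y)\theta_{j^*}$ changes the law of $J$ by $o(1)$ in total variation, uniformly for $|\tau|,|\tau'|\le TH$.
\end{lem}
\begin{proof}
The density of $J$ is a trigonometric polynomial with $H^{O(1)}$ terms. It suffices to show that the translation changes each coefficient by $O(N^{-\sigma})$, where $\sigma=\sigma(c)>0$.

Consider the frequency $(\mathbf k_0,\dots,\mathbf k_d)$ and put $\lambda_l=\mathbf k_l\cdot\theta_{j^*}$. If $|\lambda_0|$ and $|\lambda_1|$ are at most $N^{-1/(6d)}/T$, the coefficient is multiplied by $1+O(HN^{-1/(6d)})$. Otherwise we bound it by $|\E_n\e(\phi(n+\xi))|$, where
\[
\phi(n+\xi)=\sum_l\lambda_la_l(n),\qquad\phi(x)=\sum_{l\le d}\Theta_l(x/N)^{c-l}.
\]
By~\eqref{taylor}, $\Theta=\max|\Theta_l|$ lies between $N^{1/(3d)}$ and $N^{c+1}$.

Let $r\ge1$ be minimal with $\Theta\le N^{r-1/2}$. Since $c\notin\dZ$, the function $N^r\phi^{(r)}(x)$ is a power of $x/N$ times a polynomial in $x/N$ of degree at most $d$ whose largest coefficient is $\asymp\Theta$. Discard the $x$ for which $x/N$ is within $N^{-\varepsilon}$ of a root. On the remaining $O(1)$ intervals,
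\[
\Theta N^{-r-d\varepsilon}\ll|\phi^{(r)}|\ll\Theta N^{-r}.
\]
If $r=1$, apply the Kusmin--Landau inequality on the $O(1)$ intervals where $\phi'$ is monotone. If $r\ge2$, then $N^{-3/2}\le\Theta N^{-r}\le N^{-1/2}$, and we apply van der Corput's $r$-th derivative test~\cite[Chapter~2]{GK91}. For small $\varepsilon=\varepsilon(c)$, both give a power saving.
\end{proof}

From now on $\eta_0$ is fixed and $\theta=\theta_j$. We call $\beta\in\dT^C$ \emph{$K$-good} if
\[
\|\beta-\mu\theta\|\le1/K\quad\text{for some real $\mu$ with}\quad TK^{-1/3}\le|\mu|\le TK^{-1/5}.
\]
A good leading coefficient produces invariance in the direction $\theta$, whatever the lower coefficients are. This is why no Diophantine condition on $\theta$ is needed.

\begin{lem}\label{weyl}
There is $\sigma=\sigma(d)>0$ with the following property. Let $\beta$ be $K$-good, and let $B$ be an $r\times C$ matrix with entries in $\{0,1\}$. Let $\pi$ be a polynomial of degree at most $d$ with coefficients in $\dT^r$, whose coefficient of $u^d$ is $B\beta$. Let $\Phi$ be a function on $\dT^r$ bounded by $1$, with Lipschitz constant at most $K^{\sigma/r}$. If $|\tau|\le T$ and $u$ runs over an interval of $\gg K^{1/2}$ and at most $K$ integers, then
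\[
\E_u\Phi\bigl(\pi(u)+\tau B\theta\bigr)=\E_u\Phi(\pi(u))+O_r(K^{-\sigma/r}).
\]
\end{lem}
\begin{proof}
Replace $\Phi$ by its Fej\'er mean of order $K^{3\sigma/r}$. The error is acceptable, and $O_r(K^{3\sigma})$ characters $\mathbf k$ remain. Put $\lambda=\mathbf k\cdot B\theta$, so that $|\lambda|T\ll K^{3\sigma}$.

If $|\lambda|T\le K^{-4\sigma}$, the translation changes the character by $O(K^{-4\sigma})$. Otherwise the leading coefficient of $\mathbf k\cdot\pi$ is $\mu\lambda+O(K^{3\sigma-1})$ modulo $1$. For small $\sigma$ and large $K$, this has modulus between $K^{-1/2}$ and $K^{-1/6}$. Since $d\ge3$, Weyl's inequality gives $\E_u\e(\mathbf k\cdot\pi(u))\ll K^{-4\sigma}$ if $\sigma$ is small enough.
\end{proof}

\begin{lem}\label{multiplier}
Given $r$, let $\sigma'>0$ be small enough, let $K$ be large, and put $K'=\floor{K^{\sigma'}}$. Let $\beta$ be $K$-good, $\alpha\in\dT^r$ and $1\le e<d$. Then there is an integer $1\le u\le K^{1/2}$ such that $\|u^e\alpha\|\le K'^{-d-2}$ and $u^d\beta$ is $K'$-good.
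\end{lem}
\begin{proof}
Put $\Delta=K'^{-d-2}$ and $\pi(u)=(u^e\alpha,u^d\beta)$. Vinogradov's bound for small fractional parts (see~\cite{B86}) states that $\min_{1\le u\le U}\|u^l\gamma\|\ll_l U^{-\sigma_l}$ for some $\sigma_l>0$, uniformly in $\gamma\in\dT$. Apply it to one coordinate after another, taking a product of multipliers whose ranges are rapidly decreasing powers of $1/\Delta$. This gives $A_1=A_1(r,d,C)$ such that, for arbitrary $\alpha$ and $\beta$, some $1\le u\le\Delta^{-A_1}$ has $\|\pi(u)\|\le\Delta/2$.

Apply this to $(v^e\alpha,v^d\beta)$ for each $v\le K^{1/2}\Delta^{A_1}$. Each product $uv$ arises at most $\Delta^{-A_1}$ times. So a proportion $\gg\Delta^{2A_1}$ of all $u\le K^{1/2}$ satisfy $\|\pi(u)\|\le\Delta/2$.

Now use Lemma~\ref{weyl} with $\Phi(z)=\max(0,1-\|z\|/\Delta)$ and $\tau=-TK'^{-1/4}$. For small $\sigma'$ the translated average is positive. Hence some $u$ has $\|u^e\alpha\|\le\Delta$ and $\|u^d\beta-TK'^{-1/4}\theta\|\le\Delta$.
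\end{proof}

The next lemma is the central step. It covers an interval evenly by boxes on which each window above $j^*$ is insensitive to one of the variables, while level $j$ remains sensitive to all of them.

\begin{lem}\label{boxes}
There are $k\ge2$ and $\eta_1>0$, depending only on $c$ and $C$, with the following property. For large $N$ there are an integer $S\asymp N^{\eta_1}$ and a subdivision of $[j^*,j_\infty]$ into consecutive windows $W_1,\dots,W_k$ for which the following holds.

Let $p$ be any polynomial of degree less than $d$ with coefficients in $\dR^{2d}$, and let $\beta$ be $H$-good. Then there is a random affine form $y(x)=h_0+h_1x_1+\dots+h_kx_k$ with integer coefficients such that, for $x,x'\in\{0,\dots,S-1\}^k$:
\begin{itemize}
\item[(a)] the law of $y(x)$ is within $o(1)$, in total variation, of the uniform law on $\{0,\dots,H-1\}$;
\item[(b)] $h_i^d\beta$ is $S$-good for $1\le i\le k$;
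\item[(c)] $\|p(y(x))-p(y(x'))\|_{W_i}\ll1/S$ if $x$ and $x'$ differ only in coordinate $i$.
\end{itemize}
\end{lem}
\begin{proof}
We build the form in steps. At each stage it has $r$ variables $x_i\in\{0,\dots,K-1\}$. Each variable has a window $W_i$ and a degree $0\le e_i<d$, and the windows subdivide $[j^*,j_\infty]$. We maintain (a) and (b), with $K$ in place of $S$, together with the following condition.
\begin{itemize}
\item[(c$'$)] In $p(y(x))$, the coefficient $\gamma$ of any monomial of degree greater than $e_i$ in $x_i$ satisfies $\|\gamma\|_{W_i}\le K^{-d}$.
\end{itemize}
We start with $r=1$, $y=x_1$, $K=H$ and $e_1=d-1$.

Suppose that the largest degree is $e\ge1$, and for simplicity of notation let it belong to $x_1$. Put $K'=\floor{K^{\sigma'}}$, with $\sigma'<1/(2d)$ small in terms of $r$, $d$ and $C$.

For each $i\ge2$, Lemma~\ref{multiplier} gives $v_i\le K^{1/2}$ such that $(h_iv_i)^d\beta$ is $K'$-good. Substitute $x_i=b_i+v_ix_i'$, where the $b_i$ are independent and uniform in $\{0,\dots,K-1\}$. The coefficient of $x_1^e$ is now a polynomial in $x_2',\dots,x_r'$. Let $\mathcal G$ be the set of its coefficients, so that $|\mathcal G|\le r^d$.

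Divide $W_1$ into windows $W'_l$ of length at most $\log_2K'$. Since $K'$ is a fixed power of $N$, their number can be taken to be a constant. For each $l$, Lemma~\ref{multiplier} gives $u_l\le K^{1/2}$ such that $(h_1u_l)^d\beta$ is $K'$-good and
\begin{equation}\label{drop}
\|u_l^e\gamma\|_{W_l'}\le K'^{-d-1}\qquad(\gamma\in\mathcal G).
\end{equation}
Substitute $x_1=b_1+\sum_lu_lz_l$, where $b_1$ is uniform in $\{0,\dots,K-1\}$ and independent of all earlier choices. Give $z_l$ the window $W'_l$ and the degree $e-1$. Let $x_i'$ inherit $W_i$ and $e_i$. All new variables range over $\{0,\dots,K'-1\}$.

Condition (b) holds by construction. For (a), fix the values of the new variables. The $v_i$ do not depend on $b_1,\dots,b_r$, and the $u_l$ do not depend on $b_1$. So, conditionally on the previous stage, $(x_1,\dots,x_r)$ is within $O(K'K^{-1/2})$ of uniform. Thus (a) persists.

For (c$'$), note that each new coefficient is an integer combination of old coefficients with multipliers $O(K^{d-1})$. A monomial of degree greater than $e_i$ in $x_i'$ arises only from monomials of degree greater than $e_i$ in $x_i$. Its coefficient therefore has $W_i$-norm $O(1/K)$.

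A monomial of degree at least $e$ in $z_l$ receives two contributions. The first comes from monomials of degree greater than $e$ in $x_1$, and has $W_l'$-norm $O(1/K)$ by~\eqref{window}. The second comes from monomials of degree exactly $e$ in $x_1$. It is $0$ or $u_l^e\gamma$ with $\gamma\in\mathcal G$, and is bounded by~\eqref{drop}. Hence (c$'$) holds with $K'$.

Each step replaces one variable of largest degree by boundedly many variables of smaller degree. So the process ends with all $e_i=0$. The number of steps, the exponents $\sigma'$ and the windows do not depend on $p$, $\beta$ or the random choices. Let $S$ be the last value of $K$. Then (c) follows from (c$'$), since every monomial is at most $S^{d-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{uniform}]
Put $r_*=2^k\dim\cP$. Choose $\eta>0$ so small that $N^{3\eta}\le\min(H,S^{\sigma/r_*})$ for large $N$, with $\sigma$ as in Lemma~\ref{weyl}. This choice depends only on $c$ and $C$.

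\emph{Step 1: smoothing.}
Let $F_1(v)$ be the average of $F$ over $[v-\Delta,v+\Delta]$, where $\Delta=N^{-2\eta}$. Let $F_2(v)$ be the average over the same interval of the function
\[
v'\mapsto\min\bigl(2,\operatorname{Var}_{[v'-2\Delta,v'+2\Delta]}F\bigr).
\]
Then $\|F_1\|_{U^s}\le\|F\|_{U^s}$, $|F-F_1|\le F_2$ and $\int F_2\ll N^{-\eta}$. The error in replacing $F$ by $F_1$ is bounded by the average in the proposition formed with $F_2$ and $V=\Psi=1$. We may therefore assume that $F$ has Lipschitz constant $O(N^{2\eta})$ and support in $[-1,C+1]$. The bound on its variation will not be used again. The function $f_0$ then also has Lipschitz constant $O(N^{2\eta})$.

\emph{Step 2: removing $\Psi$.}
Fix $\varepsilon>0$ and a large integer $Y$. Replace $n$ by $n+qy$ and average over $1\le y\le Y$. On this range $f(n+qy)$ is within $o(1)$ of a polynomial in $y$ of degree $O_c(1)$. By Lemma~\ref{lift}(b), for any even $m$ the average in the proposition has modulus at most
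\[
\varepsilon+o(1)+\Bigl(\sum_\psi\E_n\bigl|\E_{y\le Y}\psi(y)w(f(n+qy))\bigr|^m\Bigr)^{1/m},
\]
where $\psi$ runs over $O_\varepsilon(Y^{A_0})$ bounded sequences. Fix an even $m>2A_0$, and put $s=m2^{k+1}+2k+3$.

Expand the $m$-th power. The tuples $(y_1,\dots,y_m)$ in which every value is repeated contribute $O_\varepsilon(Y^{A_0-m/2})$, which is small for large $Y$. So it suffices to show that
\begin{equation}\label{corr}
\E_n\prod_{i=1}^m\mathcal C^{\iota_i}w\bigl(f(n+qy_i)\bigr)\to0
\end{equation}
for fixed $\iota_i\in\{0,1\}$ and fixed integers $y_i$ with $y_1\notin\{y_2,\dots,y_m\}$. Implied constants may now depend on these data and on $\chi$.

\emph{Step 3: separating the scales.}
In~\eqref{corr}, replace $n$ by $n+qy$ and average over $0\le y<H$. Apply Lemma~\ref{product} with the windows $[j,j^*],W_1,\dots,W_k$. By~\eqref{taylor} we may replace $f(n+q(y+y_i))$ by $P_n(y+y_i)$.

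In the factors belonging to $W_1,\dots,W_k$ we may further replace $P_n$ by $p_n(y)=P_n(y)-a_d(n)y^d$. This follows from~\eqref{window}, because $|a_d(n)|H^d=o(2^{j^*})$. Let $G_n(y)$ be the product of these factors. In the other factors we may replace $P_n\theta_{j^*}$ by $J$.

Let $A$ be the matrix with $\theta=A\theta_{j^*}$. For $\pi\in\cP$ write $\pi^y=\pi(y+\cdot)$ and
\[
\Xi(\pi)=\prod_{i=1}^m\mathcal C^{\iota_i}f_0(\pi(y_i)).
\]
Up to $o(1)$, the average~\eqref{corr} is a bounded linear combination of expressions
\[
\Sigma=\E_{n,J}\E_y\,G_n(y)\,\zeta(J,y)\,\Xi(AJ^y).
\]
Here $\zeta$ is the product of the factors belonging to $[j,j^*]$. It satisfies $|\zeta|\le1$ and
\begin{equation}\label{zeta}
\zeta(J+\tau\theta_{j^*},y)=\zeta(J,y)+O(|\tau|/T).
\end{equation}
With probability $1-o(1)$, the leading coefficient $\beta$ of $AJ$ equals $a_d(n)\theta+O(H^{-2d})$. It is then $H$-good by~\eqref{taylor}.

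\emph{Step 4: removing the window $[j,j^*]$.}
In $\Sigma$, replace $G_n$ by its conditional expectation given $J$. For each $J$ this is a convex combination of the functions $G_n$. Fix $\delta>0$. By Lemma~\ref{jets} we may now replace $J$ by $J+\tau\theta_{j^*}$ and average over $0\le\tau\le\delta T$. By~\eqref{zeta}, we can take $\zeta$ outside this average with error $O(\delta)$. The Cauchy--Schwarz inequality in $(J,y)$ gives
\begin{equation}\label{first}
|\Sigma|^2\ll\delta^2+o(1)+\E_{J,\tau_0^0,\tau_0^1}\ \sup_{n,n'}\bigl|\E_yG_n(y)\overline{G_{n'}(y)}\,\Xi'(AJ^y)\bigr|,
\end{equation}
where $\tau_0^0,\tau_0^1\in[0,\delta T]$ and $\Xi'(\pi)=\Xi(\pi+\tau_0^0\theta)\overline{\Xi(\pi+\tau_0^1\theta)}$.

\emph{Step 5: removing the higher windows.}
Fix $\tau_0^0,\tau_0^1,n,n'$, and fix $J$ for which $\beta$ is $H$-good. Apply Lemma~\ref{boxes} to $\beta$ and
\[
p=\bigl(p_n^{(l)}/l!,\ p_{n'}^{(l)}/l!\bigr)_{0\le l<d}.
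\]
By (a), we may replace $y$ by $y(x)$ and average over $x$ and over the random form. Each of $p_n(y+y_i)$ and $p_{n'}(y+y_i)$ is a bounded integer combination of the entries of $p(y)$. So by (c), the function $G_n\overline{G_{n'}}(y(x))$ is within $o(1)$ of a product of $k$ functions bounded by $1$, the $l$-th of which does not depend on $x_l$. For a fixed form, $k$ applications of the Cauchy--Schwarz inequality bound the $2^k$-th power of the modulus of the average over $x$ by
\begin{equation}\label{cube}
\E_{x^0,x^1}\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}\Xi'\bigl(AJ^{y(x^\omega)}\bigr)+o(1),
\qquad x^\omega=(x_l^{\omega_l})_l .
\end{equation}

Consider the point $(AJ^{y(x^\omega)})_\omega\in\dT^{r_*}$ as a polynomial in a single variable $x_l^a$. Its coefficient of degree $d$ is $h_l^d\beta$ in the constant terms of the components with $\omega_l=a$, and is zero elsewhere. The product in~\eqref{cube} is a function of this point with Lipschitz constant $O(N^{2\eta})$. By (b) and Lemma~\ref{weyl}, we may add $\tau_l^a\theta$ to all components with $\omega_l=a$, for any $\tau_l^a\in[0,T]$, at a cost of $o(1)$.

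Do this for all $2k$ variables and average over the $\tau_l^a$. Put
\[
\mathcal B(\pi)=\E_{\tau_1^0,\tau_1^1,\dots,\tau_k^0,\tau_k^1}\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}\Xi'\Bigl(\pi+\sum_{l=1}^k\tau_l^{\omega_l}\theta\Bigr)\in[0,1].
\]
The Cauchy--Schwarz inequality for box norms bounds~\eqref{cube} by $\E_x\mathcal B(AJ^{y(x)})^{2^{-k}}+o(1)$. Now average over the form, use (a) again, and apply H\"older's inequality. The resulting bound does not involve $n$ or $n'$, and~\eqref{first} becomes
\begin{equation}\label{second}
|\Sigma|^2\ll\delta^2+o(1)+\Bigl(\E_{J,y}\E_{\tau_0^0,\tau_0^1}\mathcal B(AJ^y)\Bigr)^{4^{-k}}.
\end{equation}

\emph{Step 6: the Gowers norm.}
For fixed $y$, Lemma~\ref{jets} allows us to add the polynomial $\tau_*(\cdot-y)\theta_{j^*}$ to $J$ and to average over $0\le\tau_*\le T$. So up to $o(1)$, the average in~\eqref{second} is an average over points $z_i=AJ(y+y_i)$ of
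\begin{equation}\label{forms}
\E_\tau\prod_{i=1}^m\prod_{\omega\in\{0,1\}^{k+1}}\mathcal C^{\iota_i+|\omega|}f_0\bigl(z_i+L_{i,\omega}(\tau)\theta\bigr),
\end{equation}
where $L_{i,\omega}(\tau)=y_i\tau_*+\sum_{l=0}^k\tau_l^{\omega_l}$.

After division by $T$, the $2k+3$ variables range over a fixed box. Embed this box in a large torus, and regard the indicator functions of its sides as additional factors. Since $y_1$ differs from the other $y_i$, the form $L_{1,0}$ is not proportional to any other form that occurs. The generalized von Neumann inequality, which is one application of Cauchy--Schwarz for each of the other forms, now applies. It bounds~\eqref{forms} by $O_\delta(1)$ times the $U^s$ norm of $u\mapsto f_0(z_1+uT\theta)$, smoothly cut off to a bounded interval.

Since $\ell_j\cdot\theta=1$, this function is a sum of $O(1)$ translates of $F$, each multiplied by a cutoff of bounded Lipschitz norm. Such a cutoff has Fourier coefficients of bounded $\ell^1$ norm, so~\eqref{forms} is $O_\delta(\|F\|_{U^s})$. Hence $\limsup|\Sigma|\ll\delta$. As $\delta$ is arbitrary, \eqref{corr} follows.
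\end{proof}

\subsection{Proof of Proposition~\ref{nil}}
We use the following elementary fact. Let $\gamma_1,\dots,\gamma_r$ be fixed distinct real numbers, and let $I\subseteq[1/2,3]$ be a sufficiently short interval. Then
\begin{equation}\label{wronski}
\sup_{v\in I}\Bigl|\sum_ib_iv^{\gamma_i}\Bigr|\gg|I|^{r-1}\max_i|b_i| .
\end{equation}
Indeed, the Wronskian does not vanish, so at every point some derivative of order less than $r$ is $\gg\max|b_i|$. Taylor's formula then gives~\eqref{wronski}.

\begin{proof}[Proof of Proposition~\ref{nil}]
Let $\sigma>0$ be small in terms of $c$ and the nilpotency class. Expand the square and shift $n$. It then suffices to consider the average of
\[
\Psi\bigl((n+\xi_1)^c\bigr)\overline{\Psi\bigl((n+h+\xi_2)^c\bigr)}
\]
over a box $n_0<n\le n_0+N^{1-\sigma}$, $|h|\le L$, with weight $1-|h|/L$, where $N\le n_0\le2N$. We must show that this average is independent of $\xi_1,\xi_2\in[0,1]$ up to $o(1)$. We argue along an arbitrary sequence of data with $N\to\infty$, and pass to subsequences freely.

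Put $x=n+\xi_1$, $u=h+\xi_2-\xi_1$, $t=x^c$ and $t'=(x+u)^c-x^c$. The point $(t,t')$ lies in a rectangle $\cR$ with sides $\asymp N^{c-\sigma}$ and $\asymp N^{c-1}L$, which does not depend on $\xi_1,\xi_2$. On the square of the original nilmanifold, which we again call $G/\Gamma$, we have
\[
\Psi(t)\overline{\Psi(t+t')}=\Phi(g(t,t')\Gamma),\qquad g(t,t')=\exp(tv+t'v')g_0,
\]
with bounded commuting $v,v'$. We give $G$ its lower central series, and subgroups the induced filtration.

\emph{Factorization.}
As in~\cite{GT12}, choose a subsequence and a fixed rational connected subgroup $G'$ of minimal dimension such that $g=\epsilon g'\gamma$. Here $\epsilon$ is polynomial and bounded on $\cR$, the map $g'$ is polynomial with values in $G'$, and $\gamma\in\Gamma$. Put $\Gamma'=\Gamma\cap G'$.

For every nontrivial horizontal character $\Lambda$ of $G'$, the oscillation of $\Lambda\circ g'$ on $\cR$ tends to infinity. Suppose otherwise. Along a subsequence there are then $\gamma'\in\Gamma'$ such that $\Lambda(g'\gamma'^{-1})$ is bounded on $\cR$. This polynomial has bounded coefficients in coordinates that identify $\cR$ with the unit square. A coefficient of degree $i$ can be nonzero only if $\Lambda$ is nontrivial on $G'_i$. So the polynomial equals $\Lambda\circ\epsilon'$ for a polynomial map $\epsilon'$ into $G'$ that is bounded on $\cR$. But then $\epsilon'^{-1}g'\gamma'^{-1}$ takes values in $\ker\Lambda$, which contradicts minimality.

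The right logarithmic derivatives of $g'=\epsilon^{-1}g\gamma^{-1}$ are bounded on $\cR$. Hence each $\Lambda\circ g'$ has bounded partial derivatives there. Also, replacing $t$ and $t'$ by Taylor polynomials in $(n,h)$ of sufficiently large fixed degree moves $g'(t,t')\Gamma'$ by $o(1)$.

We claim that the points $g'(t,t')\Gamma'$ become equidistributed in $G'/\Gamma'$ as $(n,h)$ runs over any sub-box of fixed relative size. The proposition follows from this claim. Indeed, $\epsilon$ and the weight are nearly constant on small sub-boxes, and a change of $\xi_1,\xi_2$ changes $\epsilon$ by $o(1)$.

\emph{Proof of the claim.}
Suppose that the claim fails. Apply Theorem~C to $g'$ composed with the Taylor polynomials, with a stretched filtration as in Lemma~\ref{lift}(b). Along a subsequence we obtain a fixed $\Lambda\ne0$ such that $R=\Lambda\circ g'$ satisfies
\begin{equation}\label{resonance}
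R\bigl(x^c,(x+u)^c-x^c\bigr)=Q(x,u)+O(1)
\end{equation}
for all real $(n,h)$ in the box. Here $Q$ is a polynomial of bounded degree which is integer-valued in the variables $(n,h)$. In these variables its nonzero coefficients are $\gg1$.

Write $R=\sum_eR_e(t)t'^e$ and $Q=\sum_eQ_e(x)u^e$. Since $R$ has bounded derivatives, $Q$ has oscillation $O(N^c)$ on the box, and $Q(x,u)-Q(x,0)\ll N^{c-1}L$. Markov's inequality for polynomials then gives $\partial_uQ\ll N^{c-1}$. The sides of the box are $N^{1-\sigma}$ and $2L$, and $c\notin\dZ$. For small $\sigma$ it follows that
\[
\deg_uQ\le4c,\qquad \deg Q_0<c,\qquad \deg Q_e<c-1\quad(e\ge1).
\]
Subtract the same constant from $R$ and $Q$ so that $Q_0(0)=0$. For each $e\ge0$, the powers of $x$ in $x^{e(c-1)}R_e(x^c)$ are now different from those in $Q_e(x)$.

Write $\lesssim$ for a bound up to a factor $O(N^{O(\sigma)})$, where the constant in the exponent depends only on $c$ and the nilpotency class. We show by induction on $e$ that
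\begin{equation}\label{small}
x^{e(c-1)}R_e(x^c)\lesssim L^{-e},\qquad Q_e(x)\lesssim L^{-e}
\end{equation}
on the range of $x$. The terms of index less than $e$ contribute $\lesssim1$ to~\eqref{resonance}, and we drop them. For fixed $x$, the difference of the remaining terms is $\lesssim1$ for $|u|\le L/2$. It is also within $O(1)$ of its Taylor polynomial in $u$ of bounded degree. Comparing coefficients of $u^e$ gives
\[
c^ex^{e(c-1)}R_e(x^c)-Q_e(x)\lesssim L^{-e}.
\]
Now~\eqref{small} follows from~\eqref{wronski} with $v=x/N$.

Thus $Q\lesssim1$ on the box. A nonconstant $Q$ would have supremum $\gg L$ there, so $Q$ is constant if $\sigma$ is small. By~\eqref{resonance}, $R$ has bounded oscillation on a rectangle with sides comparable to those of $\cR$, and hence on $\cR$. This contradiction proves the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Write $\mathcal A_\xi(\varphi)=\E_n\varphi((n+\xi)^c)$. We show that
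\begin{equation}\label{goal}
\mathcal A_\xi(\varphi)=\mathcal A_0(\varphi)+o(1)
\end{equation}
uniformly for $0\le\xi\le1$. Integrating over $\xi$ and summing over dyadic ranges then gives the theorem.

Let $V_{j,\rho}$ be the coefficients of $\varphi$ from Lemma~\ref{basic}. Call a function $\varphi'$ \emph{$j$-structured over $\cN$} if there are $\psi_\rho\in\cN$ such that
\[
\varphi'(b+u)=\sum_\rho V_{j,\rho}(b)\psi_\rho(u)
\]
on every $j$-tile $[b,b')$. The function $\varphi$ itself is $0$-structured over the constants of modulus at most $1$. By Lemma~\ref{lift}(c), an $i$-structured function is a sum of $O(1)$ terms
\begin{equation}\label{coarse}
B(t)\Psi(t),\qquad B(t)=V_{i,\rho}(t)\chi_e\bigl(t\theta_i-x_i(t)\bigr),\quad\Psi\in\cN^* .
\end{equation}
Here $B$ is bounded and has variation $O(1)$ per $i$-tile.

\begin{lem}\label{climb}
For every nilfamily $\cN$ and every $\varepsilon>0$ there is a nilfamily $\cN'$ such that the following holds for large $N$. Let $i\le j$, with $2^{j-i}\le N^{\eta/2}$ and $2^j\le N^{c-1/3}$. Let $\varphi'$ be $i$-structured over $\cN$. Then there is a function $\varphi''$, $j$-structured over $\cN'$, such that $|\mathcal A_\xi(\varphi'-\varphi'')|\le\varepsilon$ for all $\xi\in[0,1]$.
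\end{lem}
\begin{proof}
On $j$-tiles with a given label, the pattern of $\varphi'$ is a linear function of the pattern of $\varphi$. Hence
\[
\varphi'(b+u)=\sum_\rho V_{j,\rho}(b)\varphi'(b_\rho+u)
\]
on every $j$-tile. Put $T=2^j$, and let $\lambda T$ be the length of the basic tile $\rho$. By~\eqref{coarse}, the pattern $\varphi'(b_\rho+u)$ is a sum of $O(1)$ terms $F(u/T)\psi(u)$. Here $F$ is supported in $[0,\lambda)$, bounded by $1$ and of variation at most $Q\asymp2^{j-i}$. The function $\psi$ lies in a nilfamily $\cN_1$ that depends only on $\cN$ and $C$.

Let $s$ be given by Proposition~\ref{uniform} for $\cN_1^*$, and let $\delta>0$ be small. Lemma~\ref{regular} gives
\[
F(u/T)=\widetilde\psi(Qu/T)+F'(u/T)\qquad(0\le u<\lambda T),
\]
with $\|F'\|_{U^s}\le\delta$. Since $Q/T\ll1$, the products $\widetilde\psi(Qu/T)\psi(u)$ and their bounded sums lie in a nilfamily $\cN'$. They define $\varphi''$.

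The difference $\varphi'-\varphi''$ is a sum of $O(1)$ functions
\[
\sum_bV_{j,\rho}(b)F'\Bigl(\frac{t-b}T\Bigr)\psi(t-b),
\]
in which only the tile containing $t$ can contribute. By Lemma~\ref{lift}(c), each of these is a bounded linear combination of functions $w\Psi$ as in Proposition~\ref{uniform}. They are formed with $V_{j,\rho}/2$, $F'/3$, the functions $\chi_e$, and $\Psi\in\cN_1^*$. The variation of $F'$ is $O_{s,\delta}(N^{\eta/2})\le N^\eta$.

Neither $\cN_1^*$ nor the number of terms depends on $\delta$. So Proposition~\ref{uniform} gives the required bound if we first take $\delta$ small and then $N$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\varepsilon>0$. Starting from level $0$, we reach a level $i$ with $2^i\asymp N^{c-1/2}$ by $O(1)$ applications of Lemma~\ref{climb}. The number of steps depends only on $c$ and $C$, because $\eta$ does not depend on the nilfamilies. We obtain a function $\varphi'$, $i$-structured over a nilfamily that depends only on $c$, $C$ and $\varepsilon$, such that $\mathcal A_\xi(\varphi-\varphi')\ll\varepsilon$ for all $\xi$.

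Write $\varphi'$ as in~\eqref{coarse}. Each $B$ now has variation $O(N^{1/2})$ on $[0,(3N)^c]$, so
\[
\E_n\sup_{0\le u\le L+1}\bigl|B((n+u)^c)-B(n^c)\bigr|\ll LN^{-1/2}=o(1).
\]
Replacing $n$ by $n+h$ and averaging over $1\le h\le L$, we get
\[
\mathcal A_\xi(B\Psi)=\E_n\,B(n^c)\,\E_{h\le L}\Psi\bigl((n+h+\xi)^c\bigr)+o(1).
\]
By Proposition~\ref{nil}, this is independent of $\xi$ up to $o(1)$. Hence $\mathcal A_\xi(\varphi)-\mathcal A_0(\varphi)\ll\varepsilon$ for large $N$. All estimates are uniform in the hierarchy and in $\varphi$, which proves~\eqref{goal}.
\end{proof}

\end{document}
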